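\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\p}{\partial}
\newcommand{\pb}{\bar\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\lel}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

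\begin{document}

\title[Blow-up for Schr\"odinger maps without symmetry]
{Finite-time blow-up for 2D Schr\"odinger maps into the sphere without symmetry.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth Schr\"odinger maps from $\R^2$ into $\S^2$, with no
symmetry, in which a degree-one harmonic map collapses at a finite time
$T$ on top of an arbitrary smooth, non-holomorphic background. The rate
is $(T-t)/\log^2(T-t)$, as found by Merle-Rapha\"el-Rodnianski in the
equivariant class, and the blow-up survives every small smooth
perturbation of the data once a single angle is adjusted. It follows that
blow-up occurs in every degree $m$, at energies arbitrarily close to
$4\pi|m|$ if $m\neq0$, and to $8\pi$ if $m=0$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}

An isotropic planar ferromagnet without damping evolves by the
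{\it Schr\"odinger map} (or {\it Landau-Lifshitz}) equation
\EQ{\label{SM}
  u_t=u\times\Delta u,\qquad u(\cdot,t):\R^2\to\S^2\subset\R^3 .}
This flow conserves the {\it energy} and the {\it degree},
\[
  \E(u)=\frac12\int|\nabla u|^2dx,\qquad
  \deg u=\frac1{4\pi}\int \J\,dx,\qquad \J:=u\cdot(u_{x_1}\times u_{x_2}),
\]
both of which are invariant under the scaling $u(x/\la,t/\la^2)$. One
always has $\E\ge4\pi|\deg|$. Equality holds for the finite-energy
harmonic maps, which are the static solutions.

We work with smooth data, $\nabla u_0\in H^\I:=\bigcap_kH^k$, and use the
standard local theory \cite{SSB,DW,McG}. There is a unique maximal solution
$u\in u_0+C([0,T);H^\I)$, and it depends continuously on $u_0$ on compact
subintervals of $[0,T)$. If $T<\I$, then $\|\nabla u(t)\|_{L^\I}$ is
unbounded as $t\to T$, and we say that $u$ {\it blows up}.

We will show that a small harmonic bubble, glued into any smooth map at a
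point where that map is not holomorphic, can be made to collapse:

\begin{thm}\label{thm:main}
Let $U:\R^2\to\S^2$ satisfy $\nabla U\in H^\I$, and suppose
$U_{x_1}+U\times U_{x_2}\neq0$ at a point $x_0$. For every small $\de>0$
there are $\epsilon>0$ and a continuous arc $(u_0^\alpha)_{|\alpha|\le1}$
of smooth maps, equal to $U$ outside a fixed disk, with
\[
  \deg u_0^\alpha=\deg U+1,\qquad
  \E(u_0^\alpha)=\E(U)+4\pi+o(1)\quad(\de\to0),
\]
for which the following holds. Every continuous arc
$\gamma:[-1,1]\to U+H^\I$ of maps into $\S^2$ with
$\sup_\alpha\|\gamma(\alpha)-u_0^\alpha\|_{H^3}<\epsilon$ contains a map
whose solution $u$ blows up, at a time $T\lec\de|\log\de|$.

For this solution $\|u_t\|_{L^2}$ is bounded. Moreover there are a
degree-one harmonic map $Q_*$, a finite-energy map $u_*$, a constant $c>0$,
and functions $\la(t)$, $\xi(t)$ such that, as $t\to T$,
\EQ{\label{asym}
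  &\Big\|\nabla\Big[u(t)-u_*-Q_*\Big(\frac{\cdot-\xi(t)}{\la(t)}\Big)\Big]
  \Big\|_{L^2}\to0,\qquad
  \la(t)=(c+o(1))\frac{T-t}{\log^2(T-t)},}
and $\xi(t)$ converges to a point within $\de^{1/2}$ of $x_0$.
\end{thm}

No symmetry is imposed on $U$ or on $\gamma$. Since every arc near
$u_0^\alpha$ meets the set of blow-up data, this set has codimension at most
one in the full phase space.

\begin{cor}\label{cor:deg}
For every $m\in\mathbb{Z}$ and $\epsilon>0$ there is a smooth map of degree
$m$, constant outside a compact set, whose solution blows up, and whose
energy is less than $4\pi|m|+\epsilon$ if $m\neq0$, and less than
$8\pi+\epsilon$ if $m=0$.
\end{cor}

Let us compare this with what is known. Solutions of small energy are global
\cite{BIKT}. So are all radial solutions, by the theorem of Gustafson-Koo
\cite{GK}, and $1$-equivariant solutions with energy below $4\pi$
\cite{BIKT2}. So too are $m$-equivariant solutions of degree $m\geq2$ with
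energy close to $4\pi m$ \cite{GKT,GNT,BPT}; Corollary~\ref{cor:deg} shows
that these last results are false without the symmetry. In degree one, harmonic maps are
unstable \cite{BT}. Merle-Rapha\"el-Rodnianski \cite{MRR} found a
codimension-one set of $1$-equivariant data which blow up at the rate
in~\eqref{asym}, and other rates were obtained in \cite{P,JXYZ}. To our
knowledge, all previous constructions of blow-up for~\eqref{SM} in the plane
are $1$-equivariant. Blow-up without symmetry is known for the harmonic map
heat-flow \cite{DPW} and for the Landau-Lifshitz equation with positive
damping \cite{WZZ}, by parabolic gluing. For wave maps, see \cite{KMS}.

\begin{rem}
The strong threshold conjecture \cite{T} predicts global regularity and
scattering in degree zero below energy $8\pi$. Its scattering part was
recently disproved \cite{W,CH}. Corollary~\ref{cor:deg} shows that $8\pi$
cannot be increased in its regularity part. We do not prove regularity below
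this level. Nor do we prove that the codimension of blow-up is exactly one,
as is expected from \cite{BW}.
\end{rem}

The proof is carried out on the covariant derivatives of the map. Identify
$\R^2$ with $\C$, and make each $T_u\S^2$ a complex line by $i=u\times$. Let
$D_1,D_2,D_t$ be the covariant derivatives along $u$, and put
$D=\frac12(D_1-iD_2)$, $\bar D=\frac12(D_1+iD_2)$. On tangent fields,
$\nabla$ means $(D_1,D_2)$. Set
\[
  \psi=\tfrac12(u_{x_1}+iu_{x_2}),\quad \chi=\tfrac12(u_{x_1}-iu_{x_2}),\quad
  \psi_1=D\psi=\bar D\chi,\quad \psi_2=\bar D\psi_1 .
\]
Then $\frac12|\nabla u|^2=|\chi|^2+|\psi|^2$ and $\J=|\chi|^2-|\psi|^2$, and
\eqref{SM} reads $u_t=4i\psi_1$. The curvature of the sphere is
$R(X,Y)=i\Im(X\bar Y)$, so
\EQ{\label{comm}
  [D,\bar D]=\tfrac12\J,\quad
  [D_t,D]=2i(\bar\psi_1\chi+\bar\psi\psi_1),\quad
  [D_t,\bar D]=2i(\bar\psi_1\psi+\bar\chi\psi_1).}
Consequently
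\EQ{\label{psi}
  D_t\psi=4i\psi_2=-iH\psi,\quad H:=-4\bar DD=-D_jD_j+\J,\qquad
  D_t\chi=4iD\psi_1,}
and for any tangent field $Y$,
\EQ{\label{Boch}
  \|\nabla Y\|_{L^2}^2=4\|DY\|_{L^2}^2-\int\J|Y|^2
  =4\|\bar DY\|_{L^2}^2+\int\J|Y|^2 .}
Since $|\nabla|Y||\le|\nabla Y|$, the scalar Sobolev inequalities apply to
tangent fields.

We also use the stereographic charts $w=(u_1+iu_2)/(1+u_3)$ and $\omega=1/w$.
In the first, $\psi$ and $\chi$ are represented by $q:=\pb w$ and $\p w$,
lengths carry the factor $2/(1+|w|^2)$, and
\EQ{\label{chart}
  D=\p+\Gamma\p w,\quad \bar D=\pb+\Gamma q,\quad
  w_t=4i(\p q+\Gamma q\,\p w),\quad \Gamma:=\frac{-2\bar w}{1+|w|^2}.}
The same formulas hold in the second. We may assume $x_0=0$ and
$U(0)=(0,0,1)$. Writing $w_U$ for the coordinate of $U$, our hypothesis is
\[
  \ka:=\pb w_U(0)\neq0 .
\]
Fix $r_0\in(0,\frac1{10})$ so that $U$ oscillates by at most $\frac1{10}$ on
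each disk of radius $4r_0$.

The bubble will be a pole $\mu/(x-\xi)$ of $w$, of size $\la=|\mu|$. Just
outside it, $q\approx b\log(|x-\xi|/\la)$ and $\dot\mu\approx2ib$. Further
out, $q$ is nearly a free wave with a point source of strength $b$. Matching
the two descriptions gives the non-local equation
\EQ{\label{formal}
  \int^{t-\la^2}\frac{b(s)}{t-s}\,ds\approx2\ka .}
Hence $\mu$ moves almost in a straight line, and we only have to aim it at
the origin.

To make this precise, write
\[
  z=x-\xi,\quad r=|z|,\quad L=|\log\la|,\quad L_0=|\log\de|,\quad
  A=\|\psi_1\|_{L^2},\quad B=\|\psi_2\|_{L^2}.
\]
The arc $u_0^\alpha$, the number $\epsilon$, and a constant $A_0=A_0(U)$ are
fixed in Section~\ref{data}. We call a solution, with data $\epsilon$-close
to this arc, {\it trapped} on $[0,t_*]$ if there are continuous functions
$\xi(t)$ and $\mu(t)\ne0$ such that for $0\le s\le t\le t_*$:
\begin{itemize}
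\item[(H1)] $|\xi|\le\de^{1/2}$, $\omega(\xi)=0$, $\p\omega(\xi)=1/\mu$, and
$|\nabla(\omega-z/\mu)|\le1/(10\la)$ for $r\le100\la$;
\item[(H2)] $|u-U|\le1/10$ and $|\nabla u|\le1/\la$ for $r\ge100\la$;
\item[(H3)] $A^2+\|\psi\|_{L^4}^4\le A_0^2$ and $B\le1/\la$;
\item[(H4)] $\la(t)\le3\la(s)$ and $t-s\le\la(s)L(s)^2$.
\end{itemize}
Implicit constants depend only on $U$, and $o(1)$ refers to $\de\to0$,
uniformly in time. We write $X\lel Y$, or $X=O_*(Y)$, for $|X|\le CL^CY$.
Here $L$ is taken at the scale appearing in $Y$, or at the current time if no
scale appears. By (H4), $\la\lec\de$, and the times at which $\la\sim2^{-j}$
lie in an interval of length $\lec2^{-j}j^2$. Summing over $j$, we get for
$\theta>0$
\EQ{\label{dyadic}
  \int_s^t\la^{-1+\theta}L^C\,dt'\lel\la(s)^\theta,\qquad
  \int_s^t\la^{-1-\theta}L^C\,dt'\lel\la(t)^{-\theta}.}
Finally, fix $a:=10^{-4}$.

The first ingredient is elliptic. It says that a trapped map looks as
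described above.

\begin{prop}\label{prop:ell}
Let $u$ be trapped on $[0,t_*]$.
\begin{enumerate}
\item At each time there is $g=o(1)$ such that the harmonic map $Q$ with
coordinate $g+\mu/z$ satisfies
\begin{gather}
  |\psi|+|\nabla u-\nabla Q|\lel1\ \text{ on }\R^2,\qquad
  \|\nabla\psi\|_{L^2}+\|\chi\psi\|_{L^2}\lec1,\label{E1}\\
  |w-g-\mu/z|+r|\nabla(w-\mu/z)|\lel r\quad
  \text{for }\la\le r\le r_0/2 .\label{E2}
\end{gather}
\item If $|t-s|\le\la(s)^2$, then
\EQ{\label{Lip}
  |\xi(t)-\xi(s)|+|\mu(t)-\mu(s)|+\la|g(t)-g(s)|\lel\la(s)^2 .}
For all $s\le t$ we have $|\xi(t)-\xi(s)|\lel\la(s)$, and the function
$\tau(t):=t_*+\la(t_*)-t$ obeys $\tau\lel\la\lel\tau$. The inequalities in
{\rm(H1)} and {\rm(H2)} are strict.
\item If in addition $B\lec\la^{-1+1/25}$, there are $b(t)$ and $d(t)$, with
$b$ continuous and $|d|\lec|b|\lec1$, such that
\begin{gather}
  q=b\log(r/\la)+d+O_*(\la/r+\la^a)\quad
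  \text{for }10\la\le r\le\la^{1-4a},\label{E3}\\
  \int|\psi_1|^2|\chi||\psi|\,dx\lec\frac{|b|^3+\la^a}{\la}.\label{E4}
\end{gather}
\end{enumerate}
\end{prop}

The proof is given in Section~\ref{relate}. The extra hypothesis in (3) is
always satisfied:

\begin{prop}\label{prop:en}
A trapped solution obeys $B\lec\la^{-1+1/25}$.
\end{prop}

This is shown in Section~\ref{energy}, from a modified energy and a virial
inequality. Any power gain over $\la^{-1}$ would do, which is why these
estimates can be crude. The logarithmic precision needed for~\eqref{asym}
comes instead from the following form of~\eqref{formal}.

\begin{prop}\label{prop:law}
If $u$ is trapped on $[0,t_*]$, then for $0\le s\le t\le t_*$,
\begin{gather}
  b=(1+o(1))\frac{2\ka L_0}{L^2},\qquad
  |(L^2b)(t)-(L^2b)(s)|\lec L_0\frac{\log L(s)}{L(s)},\label{blaw}\\
  \mu(t)-\mu(s)=2i\int_s^tb\,dt'+O_*(\la(s)^{1+a}).\label{mulaw}
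\end{gather}
\end{prop}

This is the core of the argument, and we begin with it in Section~\ref{law}.
Theorem~\ref{thm:main} then follows by a shooting argument in
Section~\ref{blowup}.

\begin{rem}
Several ideas come from earlier work. The variable $\psi$ is the
non-equivariant form of the one used in \cite{GKT,BT}, which goes back to
\cite{CSU}. The repulsive character of the conjugated operator $H$ was
exploited, under symmetry, in \cite{RS,RR,MRR}. Higher covariant derivatives
such as $\psi_2$ serve as unknowns in \cite{KKO}. An equation like
\eqref{formal} was derived formally for the heat-flow in \cite{BHK}, and is
central to \cite{DPW,WZZ}. What is new here is a way to justify it for the
undamped flow, with no decomposition into angular modes and no approximate
solution beyond the initial time.
\end{rem}

\section{The non-local equation for the bubble}\label{law}

Here we fix the data, and prove Proposition~\ref{prop:law} assuming
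Propositions~\ref{prop:ell} and~\ref{prop:en}. Let $\phi$ be a smooth radial
cut-off, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$, and let
$\phi_R=\phi(\cdot/R)$.

\subsection{The initial data}\label{data}

The function
\[
  G(s):=\frac{(1+s)^2}{s^2}\Big(\log(1+s)-\frac s{1+s}\Big)
\]
is smooth on $[0,\I)$, and $G(s)=\log s-1+O(s^{-1}\log s)$ for large $s$. With
$s=|x|^2/\de^2$, set
\[
  b_0=\frac{2\ka}{L_0},\qquad p=\frac{b_0}{2s}\int_0^sG,\qquad
  \mu_0=-i\de e^{i\alpha}\frac{\ka}{|\ka|}.
\]
Let $u_0^\alpha=U$ for $|x|\ge2r_0$, and for $|x|\le4r_0$ let $u_0^\alpha$
have coordinate
\[
  w_0=w_U+\phi_{r_0}\frac{\mu_0}x+\phi_{\sqrt\de}\,\bar x\,(p-\ka).
\]

\begin{lem}\label{lem:data}
The maps $u_0^\alpha$ are smooth, and have the degree and energy stated in
Theorem~\ref{thm:main}. They satisfy {\rm(H1)} and {\rm(H2)} strictly, with
$\xi=0$ and $\mu=\mu_0$. Also $A+\|\psi\|_{L^4}\lec1$, $B\lel\de^{-1/2}$, and
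\EQ{\label{q0}
  \pb w_0=\pb w_U+b_0f(x/\sqrt\de)+O_*(\de^2/|x|^2)\quad
  \text{for }\de\le|x|\le r_0,}
where $f:=\pb\,[\phi\,\bar x(\log|x|-1)]$.
\end{lem}

\begin{proof}
For large $s$ we have
$p-\ka=b_0(\log(|x|/\sqrt\de)-1)+O(s^{-1}\log^2s)$, and this expansion may be
differentiated. This gives~\eqref{q0}.

On $|x|\le\sqrt\de$, the function $1/w_0$ is smooth near the origin, and
$q=\frac12b_0G+(\pb w_U-\ka)$. Compare with the model in which the map is
$\mu_0/x$ and $q=\frac12b_0G$. In the model $D=h^{-1}\p h$ with
$h=s^2/(1+s)^2$. So $Dq=b_0/(2x)$, a holomorphic vector field, and
$\psi_2=0$. Use the chart $w$ for $|x|\ge\de$ and $\omega$ for $|x|\le100\de$.
Then the $j$-th derivatives of the differences from the model, both in the
map and in $\psi$, are $O((\de+|x|)^{1-j})$. Hence on this disk
\[
  |\psi|\lec1,\qquad|\psi_1|\lec1+\frac{|b_0|}{\de+|x|},\qquad
  |\psi_2|\lec\frac1{\de+|x|}.
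\]
For $\sqrt\de\le|x|\le2\sqrt\de$ the first two bounds persist, and
$|\psi_2|\lec1/\de$. For $2\sqrt\de\le|x|\le2r_0$ all three fields are
bounded, by~\eqref{chart}. This proves the bounds on $A$, $B$ and $\psi$.

Conditions (H1) and (H2) follow from the same comparison. Up to $o(1)$ in
$L^2$, $\nabla u_0^\alpha$ is the sum of $\nabla U$ and the gradient of the
concentrating harmonic map $\mu_0/x$. This gives the degree and the energy.
\end{proof}

Choose $A_0$ so that $A^2+\|\psi\|_{L^4}^4\le A_0^2-2$ on the arc for all
small $\de$. Then choose $\epsilon=\epsilon(\de)$ so small that all
$\epsilon$-close data satisfy (H1), (H2), $A^2+\|\psi\|_{L^4}^4\le A_0^2-1$ and
$B\lel\de^{-1/2}$. We also require $|\xi|+|\mu-\mu_0|\le\de^2$, and that
\eqref{q0} hold on $10\de\le|x|\le r_0$ up to a term of size $\de^{10}$ in
$H^2$.

\subsection{Derivation of the equation}

Let $u$ be trapped on $[0,t_*]$. Put $\xi_*=\xi(t_*)$, $T_*=t_*+\la(t_*)$, and
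\[
  \tau=T_*-t,\quad \ell=|\log\tau|,\quad \ell_0=\ell(0),\quad
  \nu=\ell_0/\ell^2,\quad \rho_1=\tau^{1-a},\quad \rho=\tau^{1-2a}.
\]
By Proposition~\ref{prop:ell}(2), $\ell=L+O(\log L)$ and
$|\xi-\xi_*|\lel\tau$. So \eqref{E2} and~\eqref{E3} may be centered at $\xi_*$
on $|x-\xi_*|\ge\rho_1$, where $\la/r\lel\tau^a$. We often use that $\nu$
varies slowly:
\EQ{\label{slow}
  \nu(s)\lec\nu(t)\big(\tau(s)/\tau(t)\big)^{1/2}\qquad(s\le t).}
The same holds for $\nu/\ell$ and $\nu\log\ell/\ell$. Let
$M:=1+\sup_{[0,t_*]}|b|/\nu$, which is finite.

\begin{lem}\label{lem:V}
There is a constant $K_0=2\ka+O(\log\ell_0/\ell_0)$ such that on $[0,t_*]$
\EQ{\label{V}
  4a\ell\,b(t)+\int_0^t\frac{b(s)\,ds}{t-s+\rho(t)^2}+b_0h(t)
  =K_0+O(M\nu\log\ell),}
where $h(t):=\log\big(T_*/(t+\rho(t)^2)\big)$.
\end{lem}

\begin{proof}
Cut off $q$ both at the bubble and far from it:
\[
  \Psi=\varphi\eta q,\qquad \varphi=\phi_{r_0/8},\qquad
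  \eta=1-\phi_{\rho_1}(\cdot-\xi_*).
\]
By~\eqref{chart}, $q_t=i\Delta q+4i\pb(\Gamma q\p w)$, so
\[
\begin{split}
  \Psi_t-i\Delta\Psi={}&-i(2\nabla\eta\cdot\nabla q+q\Delta\eta)+\eta_tq\\
  &+4i\varphi\eta\,\pb(\Gamma q\p w)-i(2\nabla\varphi\cdot\nabla q+q\Delta\varphi).
\end{split}
\]
Define $\cR$ by writing this as $-2\pi ib\,\de_{\xi_*}+\cR$, where
$\de_{\xi_*}$ is the Dirac mass. For $\Re\zeta>0$ let
$k_\zeta=(4\pi\zeta)^{-1}e^{-|x-\xi_*|^2/4\zeta}$, and let
$\jb{\cdot,\cdot}$ be the bilinear pairing. Duhamel's formula gives
\EQ{\label{Duh}
  \jb{\Psi(t),k_{\rho^2}}=I(t)-\frac12\int_0^t\frac{b(s)\,ds}{t-s-i\rho^2}+E(t),}
where $\rho=\rho(t)$,
\[
  I(t)=\jb{\Psi(0),k_{\rho^2+it}},\qquad
  E(t)=\int_0^t\jb{\cR(s),k_{\rho^2+i(t-s)}}\,ds .
\]
On the left of~\eqref{Duh}, the regions $|x-\xi_*|\le2\rho_1$ and
$|x-\xi_*|\ge\tau^{1-3a}$ contribute $O_*(\tau^{2a})$. Between them we use
\eqref{E3}. So the left side is
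\EQ{\label{lhs}
  b\,(\log(\rho/\la)+O(1))+O_*(\tau^a)=2a\ell\,b+O(M\nu\log\ell).}

{\it The remainder.} Split $\cR=\cR_1+\cR_2+\cR_3$. Here $\cR_1$ consists of the
first term and the Dirac mass. The other terms, multiplied by
$\phi_{\sqrt\tau}(\cdot-\xi_*)$ and by $1-\phi_{\sqrt\tau}(\cdot-\xi_*)$, make up
$\cR_2$ and $\cR_3$. By~\eqref{E1}, $\nabla q$ and $q\nabla w$ are bounded in
$L^2$ on the support of $\varphi\eta$.

The measure $\cR_1$ has total variation $\lel1$ and is supported in
$|x-\xi_*|\le2\rho_1$. Its total mass is $i\int q\Delta\eta+2\pi ib$, which is
$O_*(\tau^a)$ by~\eqref{E3}. Hence
\[
  |\jb{\cR_1,k_\zeta}|\lel\tau^a|\zeta|^{-1}+\rho_1^2|\zeta|^{-2}.
\]

Since $\pb\p w=\p q$, we have
$|\pb(\Gamma q\p w)|\lec|\nabla w|(|q\nabla w|+|\nabla q|)$. By~\eqref{E2},
$\|\cR_2\|_{L^1}\lel\rho_1^2/\tau+\la/\rho_1+\tau^{1/2}$. Therefore
$|\jb{\cR_2,k_\zeta}|\lel\tau^a|\zeta|^{-1}$.

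On the support of $\cR_3$ we have $|\nabla w|\lel1$. There $\p\pb w$ and
$\p\pb^2w$ differ from the representatives of $\psi_1$ and $\psi_2$ by
$O_*(1)$ and $O_*(1+|\nabla^2w|)$. Apply interior elliptic estimates and the
Gagliardo-Nirenberg inequality on disks of radius $r/4$, and use
Proposition~\ref{prop:en}. On this support we obtain
\[
  \|\nabla^2w\|_{L^2}\lel1,\qquad
  \|\nabla^3w\|_{L^2}+\|\nabla^2w\|_{L^4}^2\lel B+\tau^{-1/2}\lel\tau^{-1+1/25}.
\]
So $\|\cR_3\|_{L^2}\lel1$ and $\|\nabla\cR_3\|_{L^2}\lel\tau^{-1+1/25}$. With
$x'=x-\xi_*$, we have $k_\zeta=-2\zeta|x'|^{-2}x'\cdot\nabla k_\zeta$, and
$x'/|x'|^2$ is divergence free. An integration by parts gives
\[
  |\jb{\cR_3,k_\zeta}|\lec\int\frac{|\nabla\cR_3|}{|x'|}\,dx\lel\tau^{-1+1/25}.
\]

In these three bounds $\tau$ and $\rho_1$ are taken at time $s$, and
$\zeta=\rho(t)^2+i(t-s)$. Integrating over dyadic ranges of $\tau(s)$, we find
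that for $\sigma\ge\tau(t)$, the times with $\tau(s)\le\sigma$ contribute
$O_*(\sigma^a)$ to $E(t)$. In particular $E=O_*(\de^a)$.

Now take $\sigma=\tau(t)^{1/5}$. On our supports
$|\p_\zeta k_\zeta|\lec|\zeta|^{-3}$, and $\cR$ has total variation $\lel1$. So
the times with $\tau(s)>\sigma$ contribute $O_*(\tau(t)\sigma^{-3})$ to
$E(t)-E(t_*)$. Thus
\EQ{\label{Econv}
  E(t)-E(t_*)=O_*(\tau^{a/5}).}

{\it The initial term.} By~\eqref{q0},
$\Psi(0)=\Psi_1+b_0f(\cdot/\sqrt\de)+\Psi_2$. Here $\Psi_1$ is bounded in $H^2$,
$\Psi_1(\xi_*)=\ka+O_*(\de^{1/2})$, and $\|\Psi_2\|_{L^1}\lel\rho_1(0)^2$. The
number $\zeta=\rho(t)^2+it$ satisfies $\rho(0)^2\lec|\zeta|\lel\de$. So $\Psi_1$
contributes $\ka+O_*(\de^{1/4})$ to $I(t)$, and $\Psi_2$ contributes
$O_*(\de^{2a})$.

In the middle term, $|\nabla[f(\cdot/\sqrt\de)]|\lec1/|x|$, with support in
$|x|\le2\sqrt\de$. So moving the center of $k_\zeta$ from $\xi_*$ to $0$ costs
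\[
  \lec|\xi_*|\min\big(\rho(t)^{-1},\de^{1/2}|\zeta|^{-1}\big)\lel\de^{2a}.
\]
(Use the first bound for $t\le T_*/2$, and the second for $t\geq T_*/2$.) What
remains is $b_0F(\zeta/\de)$, with $F(\zeta)=(e^{\zeta\Delta}f)(0)$. Now
$\Delta f$ is $2\pi$ times the Dirac mass plus a test function. So
$F'(\zeta)=1/(2\zeta)+O(1)$, and also $|F(\zeta)|\lec1/|\zeta|$. Hence
$2F(\zeta/\de)=-h(t)+O(\log\ell_0)$.

It follows that $Z:=2I+2E+b_0h$ equals $2\ka+O(\log\ell_0/\ell_0)$ on
$[0,t_*]$. Put $K_0=Z(t_*)$. We claim that $Z-K_0=O(\nu\log\ell)$. If
$\tau\ge\de^8$, then $\nu\sim1/\ell_0$ and this is clear. If $\tau\le\de^8$, then
\[
  |h|\lec\tau/T_*,\qquad
  |I(t)-I(t_*)|\lec\tau T_*^{-3}\|\Psi(0)\|_{L^1}\lec\tau^{1/4},
\]
and the claim follows from~\eqref{Econv}.

Finally, by~\eqref{slow}, replacing $-i\rho^2$ by $\rho^2$ in the integral in
\eqref{Duh} costs $O(M\nu)$. Together with~\eqref{lhs}, this gives~\eqref{V}.
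\end{proof}

\subsection{Solving the equation}

We now prove~\eqref{blaw}. Define
\begin{gather*}
  K(t)=K_0-\int_0^t\frac{b(s)}{\tau(s)}\,ds,\qquad
  \cL y(t)=4a\ell\,y(t)+\int_0^tn(t,s)y(s)\,ds,\\
  n(t,s)=\frac1{t-s+\rho(t)^2}-\frac1{t-s+\tau(t)} .
\end{gather*}
Then $0\le n\le\tau/((t-s+\rho^2)(t-s+\tau))$, and $\cL1=\ell-h$. Since
$\tau(s)=t-s+\tau(t)$, equation~\eqref{V} becomes
\EQ{\label{V2}
  \cL b+b_0h=K+O(M\nu\log\ell).}
We have $|h|\lec\ell_0$ for $t\le T_*/2$, and $|h|\lec\tau/T_*$ for
$t\ge T_*/2$. So \eqref{V2} and~\eqref{slow} give $|K|\lec M\ell\nu$.

Regard $K$ as a function of $\ell$, so that $dK/d\ell=-b$. The function
$\tilde b=K/\ell$ then has $d\tilde b/d\ell=O(M\nu/\ell)$. By~\eqref{slow},
\[
  |\tilde b(s)-\tilde b(t)|\lec\frac{M\nu(t)}{\ell(t)}
  \Big(\big(\tau(s)/\tau(t)\big)^{1/2}-1\Big).
\]
Also $\tilde b(0)-b_0=O(\log\ell_0/\ell_0^2)$. It follows that
\[
  \cL\tilde b+b_0h=K+h\,(b_0-\tilde b)+O(M\nu/\ell)=K+O(M\nu\log\ell).
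\]
So the difference $e=b-\tilde b$ satisfies $\cL e=O(M\nu\log\ell)$.

To invert $\cL$ we use a classical fact \cite[Chapter 5, Theorem 3.1]{GLS}: the
resolvent of a locally integrable, completely monotone kernel is non-negative
and has integral at most $1$. Thus if $k$ is such a kernel, $c>0$, and
$cy+k*y=F$ on an interval, then $\sup|y|\le(2/c)\sup|F|$.

Let $V=\nu\log\ell/\ell$ and $M'=\sup|e|/V$. Fix $t_1\in[0,t_*]$, and let
$\chi_1(t)=(1-(t_1-t)/\tau(t_1))_+$ for $t\le t_1$. On the support of $\chi_1$,
$\tau\sim\tau(t_1)$, and
\[
  4a\ell(t_1)\chi_1e+\int_0^t\frac{(\chi_1e)(s)\,ds}{t-s+\rho(t_1)^2}
  =\chi_1\cL e+O(M'V(t_1)).
\]
Indeed, freezing $\ell$ and $\rho$, commuting $\chi_1$ through the integral, and
dropping the second term of $n$ all produce kernels of bounded mass. The times
$s<t_1-\tau(t_1)$ contribute $O(\chi_1(1+|\log\chi_1|)M'V(t_1))$, by~\eqref{slow}.

The kernel $1/(\sigma+\rho(t_1)^2)$ is completely monotone in $\sigma$. Hence
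$|e(t_1)|\lec(M+M'/\ell_0)V(t_1)$, and so $M'\lec M$. Therefore
\[
  \frac d{d\ell}(\ell K)=-\ell e=O\Big(M\ell_0\frac{\log\ell}{\ell^2}\Big),\qquad
  \ell^2b=\ell K+O\Big(M\ell_0\frac{\log\ell}\ell\Big).
\]
Integrating from $\ell_0$ gives $b=\nu\,(2\ka+O(M\log\ell_0/\ell_0))$. For small
$\de$ this forces $M\lec1$. Both parts of~\eqref{blaw} now follow, because
$\ell=L+O(\log L)$.

\subsection{The motion of the bubble}

Let $\tilde\mu=\frac1\pi\int w\,\pb\eta\,dx$. By~\eqref{E2} and Cauchy's formula,
$\tilde\mu=\mu+O_*(\rho_1^2)$. Using~\eqref{chart}, integrating by parts, and
then using \eqref{E2} and~\eqref{E3},
\[
  \frac{d\tilde\mu}{dt}=-\frac1\pi\int q\,\eta_t-\frac i\pi\int q\,\Delta\eta
  +\frac{4i}\pi\int\Gamma q\,\p w\,\pb\eta=2ib+O_*(\tau^a).
\]
Integrating in time gives~\eqref{mulaw}, and Proposition~\ref{prop:law} is
proved. $\Box$

\section{Energy estimates}\label{energy}

In this section we prove Proposition~\ref{prop:en}, using only parts (1) and (2)
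of Proposition~\ref{prop:ell}.

\subsection{A modified energy}

By \eqref{comm} and~\eqref{psi},
\EQ{\label{psi1}
  D_t\psi_1=4iD\psi_2+2i(\bar\psi_1\chi\psi+|\psi|^2\psi_1)=:-iS\psi_1,}
where $SY=-4D\bar DY-2(\bar Y\chi\psi+|\psi|^2Y)$ is real-linear and symmetric.
Set
\[
  \cF:=\Re\int\bar\psi_1\,S\psi_1
  =4B^2-2\Re\int\big(\bar\psi_1^2\chi\psi+|\psi|^2|\psi_1|^2\big).
\]
When we differentiate $\cF$, the terms with $D_t\psi_1$ cancel by~\eqref{psi1}.
Only the time derivatives of the coefficients of $S$ remain:
\[
  \frac{d\cF}{dt}=8\Re\int\bar\psi_2[D_t,\bar D]\psi_1
  -2\Re\int\big(\bar\psi_1^2(\psi D_t\chi+\chi D_t\psi)
  +|\psi_1|^2\p_t|\psi|^2\big).
\]
Inserting \eqref{comm} and~\eqref{psi},
\EQ{\label{dF}
  \frac{d\cF}{dt}=24\Re\int i\,\bar\psi_2\,\bar\chi\,\psi_1^2
  +O\Big(\int|\psi||\psi_1|^2|\nabla\psi_1|\Big).}
By \eqref{E1} and (H3), $\cF=4B^2+O_*(\la^{-1})$.

\subsection{Local decay}\label{decay}

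Fix a time $t_0$, and write $\la=\la(t_0)$. The map $Q$ of
Proposition~\ref{prop:ell} has $|\chi_Q|=2\la'/(\la'^2+|x-\xi'|^2)$, where
\[
  \la'=\frac{\la}{1+|g|^2},\qquad \xi'=\xi-\frac{\bar g\mu}{1+|g|^2}.
\]
Rescale the solution to {\it bubble units} $y=(x-\xi')/\la'$ and
$(t-t_0)/\la'^2$, keeping the same names for all fields. Consider a rescaled
time interval $I$ of length at most $\la^{-1/2}$, starting at $0$. By (H3),
\eqref{Boch}, \eqref{E1} and~\eqref{Lip}, on $I$ we have
\EQ{\label{units}
  &|\nabla u|\lec1,\qquad|\psi|\lel\la,\qquad
  \|\psi_1\|_{L^2}+\|\nabla\psi_1\|_{L^2}+\|\psi_1\|_{L^4}\lec\la,\\
  &|\chi|=2\jb y^{-2}+O_*(\la^{1/2}),\qquad \J=\J_0+O_*(\la^{1/2}),}
where $\jb y^2=1+|y|^2$ and $\J_0=4\jb y^{-4}$. At time $0$ the errors
$\la^{1/2}$ can be replaced by $\la$.

The operator $H$ is non-negative, so we may define $f=(1+H)^{-1}\psi_2$. By
\eqref{Boch},
\EQ{\label{fb}
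  \|f\|_{L^2}+\|\nabla f\|_{L^2}+\|\nabla Df\|_{L^2}\lec\la .}

\begin{lem}\label{lem:loc}
If $|I|=\la^{-1/2}$, then
\[
  \frac1{|I|}\int_I\int\jb y^{-4}\big(|f|^2+|\nabla f|^2\big)\,dy\,dt
  \lel\la^{7/3}.
\]
\end{lem}

\begin{proof}
Since $\psi_2=-\frac14H\psi$, equation~\eqref{psi} gives
\[
  D_tf=-iHf+F,\qquad F=-(1+H)^{-1}[D_t,H]Y,\qquad Y=f+\tfrac14\psi .
\]
Here $[D_t,H]Y=-4[D_t,\bar D]DY-4\bar D([D_t,D]Y)$. By~\eqref{comm}, both
curvature terms are $O(|\psi_1|)$. By \eqref{units} and~\eqref{fb}, the products
$|\psi_1||DY|$ and $|\psi_1||Y|$ are $O_*(\la^2)$ in $L^2$. So
$\|F\|_{L^2}+\|\nabla F\|_{L^2}\lel\la^2$.

Let $R=\la^{-1/6}$. Let $Z$ be the gradient of a convex radial function, with
$Z=y$ for $|y|\le R$ and $|\nabla^jZ|\lec R^{1-j}$. The virial identity for
$H=-D_jD_j+\J$, whose magnetic field has size $|\J|$, gives
\[
\begin{split}
  \frac d{dt}\int Z_j\Im(\bar fD_jf)\ge{}&2\int_{|y|\le R}|\nabla f|^2
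  +\int\J\,\nabla\cdot(Z|f|^2)-2\int|\J||Z||f||\nabla f|\\
  &-\frac C{R^2}\int|f|^2
  -CR\int\big(|\psi_1||f|^2+|F||\nabla f|+|f||\nabla F|\big).
\end{split}
\]
The second line is $O_*(\la^{7/3})$. In the first line, replacing $\J$ by $\J_0$
costs $O_*(R\la^{1/2}\la^2)=O_*(\la^{7/3})$. We then integrate the middle term
by parts. The region $|y|\ge R$ contributes $O(R^{-3}\la^2)$. For $|y|\le R$,
\[
  -y\cdot\nabla\J_0=\frac{16|y|^2}{\jb y^6},\qquad
  2\J_0|y||f||\nabla f|\le\frac32|\nabla f|^2
  +\frac23\,\frac{16|y|^2}{\jb y^6}|f|^2 .
\]
So the first line is at least
\[
  \int_{|y|\le R}\Big(\frac12|\nabla f|^2+\frac{5|y|^2}{\jb y^6}|f|^2\Big)
  -O_*(\la^{7/3}).
\]
The virial functional itself is $O(R\la^2)$, and $R\la^2/|I|=\la^{7/3}$. Average
over $I$. Then use Poincar\'e's inequality for $|f|$ near $y=0$, and
\eqref{fb} for $|y|\ge R$.
\end{proof}

\subsection{Conclusion}

In bubble units, the last term in~\eqref{dF} is $O_*(\la^4)$ and the first is
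$O(\la^3)$. To improve the first, write $\psi_2=f-4\bar DDf$, and note that
$D(\bar\chi\psi_1^2)=|\psi_1|^2\psi_1+2\bar\chi\psi_1D\psi_1$. Integrating by
parts and using \eqref{units} and~\eqref{fb},
\[
  \Big|\int\bar\psi_2\bar\chi\psi_1^2\Big|\lel
  \la^2\big(\|\jb y^{-2}f\|_{L^2}+\|\jb y^{-2}Df\|_{L^4}\big)+\la^{7/2}.
\]
Also $\|\jb y^{-2}Df\|_{L^4}^2\lec\la\|\jb y^{-2}\nabla f\|_{L^2}$. By
Lemma~\ref{lem:loc}, the average of $|d\cF/dt|$ over a full interval $I$ is
therefore $O_*(\la^{3+1/12})$. Over a shorter interval, $\cF$ changes by
$O_*(\la^{5/2})$.

Return to the original variables, in which $\cF$ gains a factor $\la'^{-4}$.
Cover $[0,t]$ by consecutive intervals of this kind, all full except the last.
By \eqref{dyadic} and the initial bound on $B$,
\[
  \cF(t)\lel\de^{-1}+\int_0^t\la^{-3+1/12}L^C\,dt'+\la(t)^{-3/2}
  \lel\la(t)^{-2+1/12}.
\]
So $B\lel\la^{-1+1/24}$, which proves Proposition~\ref{prop:en}. $\Box$

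\section{Relating the map to the bubble}\label{relate}

This section contains the proof of Proposition~\ref{prop:ell}. By (H1) and (H2),
$|\nabla u|\lec1/\la$ everywhere.

\subsection{Bounds on $\psi$}

By~\eqref{Boch},
$\|\nabla\psi\|_{L^2}^2+\|\chi\psi\|_{L^2}^2=4A^2+\|\psi\|_{L^4}^4\lec1$. With
conservation of energy, this shows that $|\psi|$ is bounded in $H^1$. Kato's
inequality and~\eqref{psi} give $-\Delta|\psi|\le4|\psi_2|+|\psi|^3$. So $|\psi|$
is bounded at each point by its mean over the disk of radius $\la$ about that
point, plus $C\la(B+\|\psi\|_{L^6}^3)$. The mean is $O(L^{1/2})$, and thus
$|\psi|\lel1$.

By~\eqref{Boch} we also have $\|\psi_1\|_{L^4}\lec\la^{-1/2}$. Suppose a
stereographic coordinate of $u$ is bounded on a disk of radius
$\varrho\in[\la/2,1]$. By~\eqref{chart} its Laplacian is $O(\la^{-C})$ in $L^4$,
so its gradient is $O(\la^{-C})$ in $C^{1/2}$ on the half disk. Let $v$ be this
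coordinate minus a bounded holomorphic function. Split the differentiated
Cauchy-Pompeiu formula at a large power of $\la$. At the center of the disk,
this gives
\EQ{\label{grad}
  |\nabla v|\lel\varrho^{-1}\sup|v|+\sup|\pb v|+1\lel\varrho^{-1}\sup|v|+1 .}
By (H2) this applies, in a rotated chart, on disks of a fixed radius away from
$\xi$. So $|\nabla u|\lel1$ for $r\ge r_0/4$.

\subsection{Comparison with a harmonic map}

By (H1) and (H2), the function $P=zw$ satisfies $|P|\lec\la+r$ and
$|\pb P|\lel r+\la^2/r$ for $r\le2r_0$. Apply the Cauchy-Pompeiu formula to $P$
on this disk. The part of $\pb P$ in $r\le\la$ contributes $O_*(\la^3/r)$ for
$r\geq\la$. For the rest, subtract from the kernel its first-order Taylor
polynomial in $z$:
\[
  \frac1{z'-z}-\frac1{z'}-\frac z{z'^2}=\frac{z^2}{z'^2(z'-z)}.
\]
We obtain numbers $\mu'$ and $g$ with $P=\mu'+gz+O_*(r^2)$, that is,
\EQ{\label{Laurent}
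  w=g+\mu'/z+O_*(r)\qquad(\la\le r\le r_0).}
Evaluating on $r=\la$ and on $r=\la^{1/2}$ shows that $|\mu'|\sim\la$ and
$|g|\lec1$.

Consider $\tilde w=g+(1-\phi_\la(z))(w-g-\mu'/z)$. It is bounded, and
$\pb\tilde w$ is bounded in $L^4$. So $\tilde w$ is bounded in $C^{1/2}$ on
$r\le r_0/2$. In the same way, $u$ is bounded in $C^{1/2}$ on $r\ge r_0/4$. On the
other hand, $\|u_t\|_{L^2}\le4A_0$ and $t\lel\de$, so
$\|u(t)-U\|_{L^2}=o(1)$. By interpolation, $\tilde w-w_U$ and $u-U$ are uniformly
$o(1)$ in the respective regions. Hence $g=o(1)$, and $|u-U|\le0.03$ for
$r\ge100\la$.

Now let $v=\omega-z/(\mu'+gz)$ on $r\le200\la$. By~\eqref{Laurent}, $v=O_*(\la)$ on
the boundary, and $\pb v=O_*(1)$ inside. So $v=O_*(\la)$ throughout, and
\eqref{grad} gives $\nabla v=O_*(1)$ for $r\le150\la$. At $z=0$ this says
$1/\mu-1/\mu'=O_*(1)$. Thus $\mu'=\mu+O_*(\la^2)$, and we may replace $\mu'$ by
$\mu$.

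For $100\la\le r\le r_0/2$, apply~\eqref{grad} to $w-g-\mu/z$ on disks of radius
$r/2$. Altogether we have proved \eqref{E1} and~\eqref{E2}. We have also shown
that the bounds on $\omega$ and $u$ in (H1) and (H2) are strict.

\subsection{Dependence on time}

If $|t-s|\le\la(s)^2$, then $\|u(t)-u(s)\|_{L^2}\lec\la(s)^2$. Moreover
$u=Q+O_*(\la)$ for $r\lec\la$. Rescale by $\la(s)$ about $\xi(s)$. As long as the
rescaled parameters stay near their values at time $s$, the two maps $Q$
therefore differ by $O_*(\la)$ in $L^2$ of the unit disk. The map
$(g,\mu,\xi)\mapsto Q$ is an immersion into this space. So~\eqref{Lip} follows,
by the continuity of $\mu$ and $\xi$ and the bound $g=o(1)$.

Adding up~\eqref{Lip} and using~\eqref{dyadic} gives
$|\xi(t)-\xi(s)|\lel\la(s)$. In particular $|\xi|\lel\de$. The bound
$\tau\lel\la$ is part of (H4). For the converse, either $\la(t_*)\ge\la(t)/2$, or
$\la$ halves between $t$ and $t_*$. By~\eqref{Lip} the latter takes a time at
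least $\la(t)L(t)^{-C}$. This proves part (2).

\subsection{The logarithmic profile}

We work at a fixed time, in the bubble units of Section~\ref{decay}. Now
$\|\psi_2\|_{L^2}\lec\la^{1+1/25}$. Put $R=\la^{-1/200}$. On $|y|\le R$ we have
$|\chi|\sim\jb y^{-2}$, so we can form the scalar functions
\[
  X=\psi_1/\chi,\qquad \Phi=\chi\bar\psi .
\]
They satisfy
\[
  \pb X=\psi_2/\chi-\psi_1^2/\chi^2,\qquad
  \pb\Phi=|\chi|^2\bar X+\psi_1\bar\psi,\qquad |\Phi|\lel\la\jb y^{-2}.
\]

The first right side is $O(R^2\la^{1+1/25})$ in $L^2(|y|\le R)$. Taking its Cauchy
transform, we can write
\[
  X=\sum_{k\ge0}c_ky^k+X',\qquad \|X'\|_{L^4(|y|\le R)}\lec\la R^{-2}.
\]
Since $\|\psi_1\|_{L^2}\lec\la$, orthogonality gives $|c_0|+|c_1|\lec\la$, and
$|c_k|\lec\sqrt k\,\la R^{1-k}$ for $k\ge2$. Hence on $|y|\le R/2$,
\EQ{\label{X}
  X=c_0+c_1y+O(\la|y|^2/R)+X'.}

Insert this into the equation for $\Phi$, with $|\chi|^2=4\jb y^{-4}+O_*(\la\jb
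y^{-2})$. Apply the Cauchy-Pompeiu formula on $|y|\le R/2$. With $s=|y|^2$, the
two main terms integrate explicitly, and for $|y|\le R/4$
\[
  \Phi=\bar c_0\frac{4\bar y}{1+s}
  +\bar c_1\frac4{y^2}\Big(\log(1+s)-\frac s{1+s}\Big)+O_*(\la/R).
\]
On the circle $|y|=R^{1/2}$, both $\Phi$ and the second term are $O_*(\la/R)$. So
$c_0=O_*(\la R^{-1/2})$. As $\psi/\chi=\bar\Phi/|\chi|^2$, we arrive at
\EQ{\label{profile}
  \psi/\chi=c_1y^2G(s)+O_*(\la R^{-1/2}\jb y^4)\qquad(|y|\le R^{1/8}).}

In the original variables, $q=(\psi/\chi)\,\p w$ and $\p w=-\mu/z^2+O_*(1)$. Also
$z=\la'y+O(\la)$. So for $10\la\le r\le\la^{1-4a}$,
\[
  q=-\frac{\mu c_1}{\la'^2}(\log s-1)+O_*\big(|y|^{-1}+R^{-1/2}|y|^2\big).
\]
This is~\eqref{E3}, with $b=-2\mu c_1/\la'^2$ and $d=b(\log(\la/\la')-\frac12)$.

Next we estimate the integral in~\eqref{E4}, in bubble units. By \eqref{X} and
\eqref{profile}, the region $|y|\le R^{1/8}$ contributes
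$O(|c_1|^3)+O_*(\la^3R^{-1/4})$. Outside this region $|\chi|\lel R^{-1/4}$, and
the contribution is $O_*(\la^3R^{-1/4})$. Since $|c_1|\sim\la|b|$, undoing the
scaling gives~\eqref{E4}.

Finally, replace $b$ by $\frac1{2\pi}\int q\,\Delta\phi_{\la^{1-a}}(z)\,dx$, and
change $d$ accordingly. By~\eqref{E3} this alters $b$ by $O_*(\la^a)$, and the
new $b$ is continuous in time. The proof of Proposition~\ref{prop:ell} is
complete. $\Box$

\section{Blow-up}\label{blowup}

We now combine the three propositions.

\medskip

\noindent
{\it Proof of Theorem~\ref{thm:main}}: Write
\[
  \frac{i|\ka|}{\ka}\,\mu=X+iY=\la e^{i\vartheta}.
\]
For the data $\gamma(\alpha)$, we have $\vartheta(0)=\alpha+o(1)$.

{\it The solution stays trapped while $|\vartheta|\le1.2$.} Suppose that it is
trapped on $[0,t_*]$, with $|\vartheta|\le1.2$ there. By
Proposition~\ref{prop:law}, for $s\le t\le t_*$,
\EQ{\label{line}
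  (X+iY)\Big|_s^t=-4|\ka|L_0\int_s^t\frac{1+o(1)}{L^2}\,dt'+o(\la(s)).}
Since $X\ge0.36\la$, this gives $\la(t)\le2.9\la(s)$ and
$L_0\int_s^tL^{-2}dt'\lec\la(s)$. If $t-s\ge\la(s)$, then $L\lec L(s)$ on the
first half of $[s,t]$, by Proposition~\ref{prop:ell}(2). Hence in all cases
\EQ{\label{H4}
  t-s\lec\la(s)L(s)^2/L_0 .}
So (H4) holds strictly.

By \eqref{psi1}, \eqref{E4} and~\eqref{blaw},
\[
  \Big|\frac d{dt}A^2\Big|=4\Big|\Im\int\bar\psi_1^2\chi\psi\Big|
  \lec\frac{L_0^3L^{-6}+\la^a}\la .
\]
By~\eqref{H4}, the time integral of the right side is
$\lec\sum_{j\gtrsim L_0}L_0^2j^{-4}+o(1)=o(1)$. Also, by~\eqref{psi} and an
integration by parts,
\[
  \Big|\frac d{dt}\|\psi\|_{L^4}^4\Big|
  \lec\int|\psi|^2|\nabla\psi||\psi_1|\lel1,
\]
whose time integral is $o(1)$ by~\eqref{dyadic}. With
Proposition~\ref{prop:en}, this shows that (H3) holds strictly. So do (H1) and
(H2), by Proposition~\ref{prop:ell}. The zero $\xi$ of $\omega$ is
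non-degenerate, so $\xi$ and $\mu$ extend continuously. By a continuity
argument, the solution is trapped for as long as it exists and
$|\vartheta|\le1.2$.

{\it Choice of the angle.} Let $\mathcal A_\pm$ be the set of $\alpha\in[-1,1]$ for
which the solution with data $\gamma(\alpha)$ has $\pm\vartheta(t)>0.9$ at some
time $t$, with $|\vartheta|<1.2$ on $[0,t]$. These sets are relatively open, by
continuous dependence on the data, and $\pm1\in\mathcal A_\pm$.

They are also disjoint. Indeed, if $\pm\vartheta(s)>0.9$, then
$\pm Y(s)\ge0.7\la(s)$. By~\eqref{line}, $Y$ afterwards changes only by
$o(\la(s))$ while $|\vartheta|<1.2$, and so it keeps its sign.

As $[-1,1]$ is connected, some $\alpha$ lies in neither set. The corresponding
solution has $|\vartheta|\le0.9$, and is trapped, on its whole interval of
existence $[0,T)$. By~\eqref{H4}, $T\lec\de L_0$. So the solution blows up. Since
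$|\nabla u|\lec1/\la$, and by (H4), we have $\la(t)\to0$ as $t\to T$.

{\it The asymptotics.} First, $\|u_t\|_{L^2}=4A$ is bounded, so $u(t)-u_*\to0$ in
$L^2$ for some map $u_*$. Letting $t_*\to T$ in Proposition~\ref{prop:ell}(2), we
see that $\xi(t)$ converges and $L(t)/|\log(T-t)|\to1$. By~\eqref{blaw}, $L^2b$
has a limit $\beta\neq0$. Then~\eqref{mulaw} gives
\[
  \mu(t)=-2i\beta\,(1+o(1))\frac{T-t}{\log^2(T-t)}\qquad(t\to T).
\]

Let $t\le t'$ with $T-t'\ge(T-t)/2$, so that $\|u(t)-u(t')\|_{L^2}\lel\la(t)$.
Averaging~\eqref{E2} over $r\sim\la^{1/2}$ gives $|g(t)-g(t')|\lel\la^{1/2}$. For
$r\lec\la^{1/4}$, the field $\nabla u-\nabla Q$ is $O_*(\la^{1/4})$ in $L^2$, by
\eqref{E1}. For $r\gtrsim\la^{1/4}$, $\nabla Q$ is $O(\la^{3/4})$ in $L^2$, and
$\Delta u$ is $O_*(1)$ in $L^2$ because $|\Delta u|\le4|\psi_1|+|\nabla u|^2$. By
interpolation in this outer region,
\[
  \big\|(\nabla u-\nabla Q)\big|_t^{t'}\big\|_{L^2}\lel\la(t)^{1/4}.
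\]
Summing over dyadic values of $T-t$, we find that $g$ has a limit $g_*$, and that
$\nabla u-\nabla Q$ converges in $L^2$. The limit is $\nabla u_*$, since
$\nabla Q\rightharpoonup0$. This proves~\eqref{asym}, where $Q_*$ is the map with
coordinate $g_*-i\beta/(|\beta|x)$, and $c=2|\beta|$. $\Box$

\medskip

\noindent
{\it Proof of Corollary~\ref{cor:deg}}: The reflection $x_2\mapsto-x_2$ preserves
\eqref{SM} and changes the sign of the degree. So we may assume $m\ge0$. Choose a
non-constant smooth map $U$ of degree $m-1$, constant outside a compact set, with
$\E(U)<4\pi|m-1|+\epsilon/2$. For $m\ne1$, such a map is obtained by cutting off a
harmonic map far from the origin. For $m=1$, any small perturbation of a constant
will do. The map $U$ is not holomorphic, since it is constant on an open set. Now
apply Theorem~\ref{thm:main} with $\gamma(\alpha)=u_0^\alpha$ and $\de$ small.
$\Box$

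\end{document}
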